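\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\rho}{\varrho}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\DeclareMathOperator{\vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Poisson spacings for the roots of polynomial congruences}
\author{Claude}
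\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that sets built by the Chinese Remainder Theorem from local sets of bounded size have Poisson spacing statistics for almost all moduli, as soon as a positive proportion of the local sets have two or more elements. This applies to the roots modulo $q$ of any integral polynomial with at least two distinct complex roots.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Zz[X]$ be irreducible of degree at least $2$. A classical theorem of Hooley~\cite{hooley} states that the fractions $a/q$ with $f(a)\equiv 0\mods q$, collected over all moduli $q\le x$, become equidistributed in $\Rr/\Zz$. For a family of quadratic polynomials, Marklof and Welsh~\cite{mw} determined the fine-scale statistics of this collection, which are governed by hyperbolic geometry. In another direction, Kowalski and Soundararajan~\cite{ks} showed that the roots to a \emph{single} typical modulus are already equidistributed. These results leave open how the roots to a single modulus are spaced. In this paper we show that, in every degree, they are typically spaced like the points of a Poisson process.

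The problem is a case of a question of Granville and Kurlberg~\cite{gk}. They asked whether sets defined by the Chinese Remainder Theorem have Poisson spacings under weak hypotheses, in the way that sums of independent random variables obey the Central Limit Theorem. Extending work of Hooley~\cite{hooley2} on reduced residues and of Kurlberg and Rudnick~\cite{kr} on squares, they proved this when the set modulo $p$ has $p^{1-o(1)}$ elements and contains every pattern about as often as a random set would. We settle the question at the opposite extreme, where the sets modulo $p$ have bounded size. Here one must discard some moduli, but no randomness hypothesis is needed.

To state the results, let a set $A_{p^v}\subset\Zz/p^v\Zz$, possibly empty, be given for every prime power $p^v>1$. For $q\ge1$, let $A_q$ consist of the classes modulo $q$ that reduce into $A_{p^v}$ whenever $p^v\Vert q$, and put $\rho(q)=|A_q|$. As in~\cite{ks}, we write $\cQ$ for the set of $q$ with $\rho(q)\ge1$, and $\cQ(x)=\cQ\cap[1,x]$. Our only hypothesis concerns the sizes of the sets $A_p$.

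\begin{assumption}\label{ass}
There are constants $D\ge2$, $0<\alpha\le1$ and $x_0\ge2$ such that $\rho(p)\le D$ for every prime $p$, and
$$
\sum_{\substack{p\le x\\ \rho(p)\ge2}}\log p\ge\alpha x\qquad\text{for all }x\ge x_0.
$$
\end{assumption}

Given $q\in\cQ$, list the numbers $\rho(q)a/q$, where $a$ runs over the integers whose class lies in $A_q$, as
$$
\cdots<\xi_{-1}<\xi_0\le0<\xi_1<\xi_2<\cdots.
$$
The gaps $\xi_{j+1}-\xi_j$ have period $\rho(q)$ and mean $1$. In a Poisson process they would be independent exponential variables. For $r\ge1$ and a finite set $\cJ$ of consecutive integers, we measure the deviation from this behavior by
$$
E_r(q;\cJ)=\sup_{t_1,\ldots,t_r\ge0}\Big|\frac{|\{j\in\cJ\,:\,\xi_{j+i}-\xi_{j+i-1}>t_i\text{ for }1\le i\le r\}|}{|\cJ|}-e^{-t_1-\cdots-t_r}\Big|.
$$
When $\cJ$ is a full period, we write simply $E_r(q)$.

\begin{theorem}\label{thm1}
Under \textup{Assumption~\ref{ass}}, let $r\ge1$ and $0<\eps<1$. There is $c>0$ such that all but $O(|\cQ(x)|(\log x)^{-c})$ moduli $q\in\cQ(x)$ satisfy
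$$
E_r(q;\cJ)\le\eps
$$
for every set $\cJ$ of at least $\rho(q)^\eps$ consecutive integers.
\end{theorem}

\begin{remark}
(1) By a diagonal argument, there is a subset of $\cQ$ of relative density $1$ along which $E_r(q)\to0$ for every $r$. This is Poisson behavior in the sense of~\cite{gk}. The theorem says more, since the same statistics appear in \emph{every} run of $\rho(q)^\eps$ consecutive elements, for instance among the smallest ones.

(2) An exceptional set is necessary even if $\rho(q)\to\infty$. Moreover, the theorem becomes false if the bound $\rho(p)\le D$ is relaxed to $\rho(p)\le(\log\log p)^2+2$. Both facts are proved in Section~\ref{sec-ex}.
\end{remark}

We deduce Theorem~\ref{thm1} from a quantitative statement about correlations. For $m\ge1$, a bounded interval $I\subset\Rr$ and a box $B\subset\Rr^{m-1}$ (that is, a product of intervals), put
$$
R_m(q;I,B)=\frac1{|I|}\big|\{j_1,\ldots,j_m\text{ distinct}\,:\,\xi_{j_1}\in I,\ (\xi_{j_2}-\xi_{j_1},\ldots,\xi_{j_m}-\xi_{j_1})\in B\}\big|.
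$$
For $m=1$ the last condition is void, and we agree that $\vol(B)=1$.

\begin{theorem}\label{thm2}
Under \textup{Assumption~\ref{ass}}, let $m\ge1$, $T\ge1$ and $0<\eps<1$. There is $c>0$ such that all but $O(|\cQ(x)|(\log x)^{-c})$ moduli $q\in\cQ(x)$ satisfy
$$
R_m(q;I,B)=\vol(B)+O\big((\log x)^{-c}\big),
$$
uniformly for all intervals $I$ with $|I|\ge\rho(q)^\eps$ and all boxes $B\subset[-T,T]^{m-1}$.
\end{theorem}

In both theorems the constants depend on the sets $A_{p^v}$ only through $D$, $\alpha$ and $x_0$.

The closest earlier result is due to Kurlberg and Lester~\cite{kl}, who proved Poisson spacings for the lattice points on almost all circles that contain any. Like the fractions $a/q$, the angles of these points are sums with one term for each prime factor. When the terms are independent random variables, one is in the setting of the number partitioning problem, where Poisson statistics are also known~\cite{bcmn}. For circles, the term attached to $p$ depends on $p$ alone, and the comparison with the random model is made in~\cite{kl} through Hecke $L$-functions. In our problem that term involves the inverse of $q/p$ modulo $p$, and the sets $A_p$ are arbitrary, so no $L$-function is available.

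Instead we use the device behind the equidistribution theorems of~\cite{hooley} and~\cite{ks}. If $q=sw$ with $s$ and $w$ coprime, then
\begin{equation}\label{eq-crt}
\frac aq\equiv\frac{\overline w a}{s}+\frac{\overline s a}{w}\pmod 1,
\end{equation}
where a bar denotes an inverse modulo the denominator. When $s$ is small, $\overline w$ acts on $A_s$ as a random dilation. Thus $A_q/q$ is a union of translates of a randomly dilated set, by amounts over which we have little control. Such translations are harmless for equidistribution, but they affect spacings, because the translates interlace. We deal with them in two steps. First we show that a random dilate has the expected correlations with \emph{all} of its translates at once, provided one counts only elements that differ modulo many primes. Then we show, using bilinear sums of Kloosterman fractions, that nearby elements of $A_q$ do differ modulo many primes.

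\subsection*{Outline of the paper}
Section~\ref{sec-ex} contains the application to polynomials and the two counterexamples. After the preliminary lemmas of Section~\ref{sec-prelim}, the two steps just described are carried out in Sections~\ref{sec-main} and~\ref{sec-close}. They are combined in Section~\ref{sec-proof}.

\section{Examples and counterexamples}\label{sec-ex}

\subsection{Roots of polynomial congruences}

We start with the problem that opened the paper.

\begin{theorem}\label{thm-pol}
Let $f\in\Zz[X]$ be non-zero with at least two distinct complex roots, and let $A_q$ be the set of roots of $f$ modulo $q$. Then the conclusions of Theorems~\textup{\ref{thm1}} and~\textup{\ref{thm2}} hold.
\end{theorem}

\begin{proof}
We have $\rho(p)\le\deg f$ unless $p$ divides every coefficient of $f$, so $\rho(p)$ is bounded. Also $\rho(p)\ge2$ for all large primes that split completely in the splitting field of $f$. These have positive density by the Chebotarev density theorem, and Assumption~\ref{ass} follows.
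\end{proof}

\begin{example}
For $f=X^2-1$ or $f=X^2-X$, every modulus belongs to $\cQ$. So the square roots of unity modulo $q$, and likewise the idempotents, have Poisson spacings along a set of integers $q$ of density $1$.
\end{example}

\begin{example}
We may replace $A_{p^v}$ by the empty set for all $p$ outside a given set of primes, as long as Assumption~\ref{ass} survives. For instance, Theorem~\ref{thm-pol} remains true for moduli composed of primes that split completely in a fixed number field.
\end{example}

\subsection{Exceptional moduli}

For the dense sets of~\cite{gk}, Poisson statistics hold as soon as the mean spacing tends to infinity. There is no such statement in our setting.

\begin{proposition}
For $f=X^2-X$ there is a sequence of squarefree $q$ with $\rho(q)\to\infty$ and $\liminf E_1(q)\ge1/2$.
\end{proposition}

\begin{proof}
Let $q=p_1\cdots p_k$, where $p_1>4^k$ and $p_2,\ldots,p_k$ are distinct primes congruent to $1$ modulo $p_1$. Half of the roots $a$ are divisible by $p_1$, and for each of them $a+q/p_1$ is again a root. Hence at least half of the normalized gaps are at most $2^k/p_1<2^{-k}$.
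\end{proof}

\subsection{Local sets of unbounded size}

\begin{proposition}
There are sets with $2\le\rho(p)\le(\log\log p)^2+2$ for all $p$, and a constant $\eps>0$, such that for large $x$ at least half of the moduli $q\in\cQ(x)$ satisfy $E_1(q)\ge\eps$.
\end{proposition}

\begin{proof}
Let $A_p=\{1,\ldots,\lfloor(\log\log p)^2\rfloor+2\}$, and let $A_{p^v}$ be empty for $v\ge2$, so that $\cQ$ is the set of squarefree numbers. The series $C=\sum_p1/(p\rho(p))$ converges. Hence $\sum_{p\mid q}1/\rho(p)\le4C$ for all but $x/4$ integers $q\le x$, and so for more than $55$ percent of $\cQ(x)$ when $x$ is large. For such $q$, the proportion of $a\in A_q$ with $a+1\in A_q$ is at least
$$
\prod_{p\mid q}\Big(1-\frac1{\rho(p)}\Big)\ge4^{-4C}.
$$
Each of these $a$ gives a normalized gap $\rho(q)/q$, which tends to $0$ as $q\to\infty$.
\end{proof}

\section{Preliminaries}\label{sec-prelim}

From now on Assumption~\ref{ass} is in force. Implied constants may depend on $D$, $\alpha$, $x_0$ and the other fixed parameters, and $x$ is large in terms of all of these. We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Zz$. Put
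$$
L=\log x,\quad \ell=\log\log x,\quad y=\exp(\ell^2),\quad P_0=\exp(L^{3/4}),\quad z=x^{1/\ell^2},\quad \beta=\frac{\alpha}{10},
$$
and fix $0<\delta\le1/4$ so small that
\begin{equation}\label{eq-delta}
3\delta\big(D^2+\log(1/\delta)\big)\le\beta/10.
\end{equation}

\subsection{Typical elements of $\cQ$}

For $q\in\cQ$, let $s=s(q)$ be the product of the primes $p\Vert q$ with $y<p\le z$ and $\rho(p)\ge2$, and let $w=w(q)=q/s$. Given $0<\eta\le\beta/20$, we call $q$ \emph{$\eta$-typical} if
\begin{enumerate}
\item $s$ has at most $3\ell$ prime factors;
\item $s$ has at least $\beta\ell$ prime factors larger than $P_0$;
\item $\rho(w)\le L^\eta$.
\end{enumerate}
We call $s$ \emph{admissible} if $s=s(q)$ for some $q$ satisfying (1) and (2). For such $s$ we always write $k=\omega(s)$ and $M=\rho(s)$. Then
\begin{equation}\label{eq-M}
s\le z^{3\ell}\le\sqrt x,\qquad L^{\beta\log2}\le 2^k\le M\le D^k\le L^{3\log D}.
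\end{equation}

\begin{lemma}\label{lm-typ}
\emph{(1)} We have $|\cQ(x)|\gg x/L$, and $|\cQ(x/Y)|\ll|\cQ(x)|/Y$ for $1\le Y\le\sqrt x$.

\emph{(2)} All but $O(|\cQ(x)|L^{-\eta/5})$ elements of $\cQ(x)$ are $\eta$-typical.
\end{lemma}

\begin{proof}
Let $g\ge0$ be multiplicative, with $g(p)\le D$ and $g(p^v)\le p^{v/4}$ for $v\ge2$. The standard upper bound for multiplicative functions~\cite[Th.~01]{ht} and the lower bound of~\cite[Lemma~3.1]{ks} give, respectively,
$$
\sum_{q\in\cQ(x)}g(q)\ll\frac x{\log x}\exp\Big(\sum_{p\in\cQ(x)}\frac{g(p)}p\Big),\qquad
|\cQ(x)|\gg\frac x{\log x}\exp\Big(\sum_{p\in\cQ(x)}\frac1p\Big).
$$
Part (1) follows on taking $g=1$. We also see that the mean of $g$ on $\cQ(x)$ is
$$
\ll\exp\Big(\sum_{p\in\cQ(x)}\frac{g(p)-1}p\Big).
$$

We use this three times. The mean of $2^{\omega(s)}$ is $O(L)$, so condition (1) fails for a proportion $\ll L\,2^{-3\ell}\le1/L$ of $\cQ(x)$. Next, Assumption~\ref{ass} and partial summation give
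$$
\sum_{\substack{P_0<p\le z\\ \rho(p)\ge2}}\frac1p\ge\alpha\log\frac{\log z}{\log P_0}-O(1)\ge2\beta\ell.
$$
If $\omega'$ counts the prime factors of $s$ above $P_0$, the mean of $2^{-\omega'}$ is therefore $O(e^{-\beta\ell})$, and (2) fails for a proportion $\ll(2/e)^{\beta\ell}\le L^{-\beta/4}$. Finally, the sum of $1/p$ over $p\le y$ and $z<p\le x$ is $4\log\ell+O(1)$. So the mean of $\rho(w)^{1/4}$ is $O(\ell^{4D})$, and (3) fails for a proportion $\ll\ell^{4D}L^{-\eta/4}$.
\end{proof}

\subsection{Linear forms modulo a prime}

The first part of the next lemma is a Littlewood--Offord inequality, proved by the usual Fourier argument (compare Hal\'asz~\cite{halasz}).

\begin{lemma}\label{lm-lo}
Let $p>D$ be prime, and let $A\subset\Zz/p\Zz$ with $2\le|A|\le D$. Let $X_1,\ldots,X_S$ be independent and uniform on $A$. Given $t\in\Zz/p\Zz$ and non-zero $c_1,\ldots,c_S\in\Zz/p\Zz$, let $\varpi$ be the probability that $t+c_1X_1+\cdots+c_SX_S\in A$.

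\emph{(1)} We have $\varpi\le D(1/p+\sqrt{D/S})$.

\emph{(2)} If $S\ge2$, or if $S=1$, $c_1=1$ and $t\ne0$, then $\varpi\le1-D^{-2}$.
\end{lemma}

\begin{proof}
(1) Let $\phi(h)=|A|^{-1}\sum_{a\in A}e(ha/p)$, and pick distinct $a,a'\in A$. Since $1-|\cos\pi\theta|\ge4\|\theta\|^2$, we have
$$
|\phi(h)|\le1-\frac2{|A|}\Big(1-\Big|\cos\frac{\pi h(a-a')}p\Big|\Big)\le\exp\Big(-\frac8D\Big\|\frac{h(a-a')}p\Big\|^2\Big).
$$
By Fourier inversion and H\"older's inequality, $\sum c_iX_i$ takes any given value with probability at most
$$
\frac1p\sum_{h\mods p}\prod_{i=1}^S|\phi(c_ih)|\le\frac1p\sum_{h\mods p}|\phi(h)|^S\le\frac1p+\int_\Rr e^{-8S\theta^2/D}\,d\theta\le\frac1p+\sqrt{\frac DS}.
$$

(2) The set $A$ is not invariant under any non-zero translation, which settles the case $S=1$. If $S\ge2$, we condition on $X_3,\ldots,X_S$ and so assume $S=2$. For the same reason, $t+c_1A+c_2a=A$ holds for at most one $a$. Hence at least one of the $|A|^2$ values of $(X_1,X_2)$ gives a sum outside $A$.
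\end{proof}

\subsection{Kloosterman fractions}

We need to know that the inverse of a product of two primes is rarely close to $0$ after any fixed dilation, even when the primes are far smaller than the modulus. The double use of H\"older's inequality below is Karatsuba's~\cite{karatsuba} (see also~\cite{bg}). The average over the modulus by means of the divisor bound is as in Fouvry and Shparlinski~\cite{fs} and Irving~\cite{irving}. Call $P$ \emph{dyadic} if $P=2^iP_0<z$ for some integer $i\ge0$.

\begin{lemma}\label{lm-kl}
There is a set $\cE$ of positive integers with $\sum_{d\in\cE}1/d\ll P_0^{-1/5}$ and the following property. Let $2\le d\le x$ with $d\notin\cE$, let $(a,d)=1$, let $P_1,P_2$ be dyadic, and let $1/L\le\theta\le1/4$. Then the number of pairs of primes $p_i\in(P_i,2P_i]$ not dividing $d$ with $\|a\,\overline{p_1p_2}/d\|\le\theta$ is
$$
\ll\theta\ell\,\frac{P_1P_2}{\log P_1\log P_2}.
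$$
\end{lemma}

\begin{proof}
Suppose first that $d\le\sqrt{P_0}$. Since $a\,\overline{p_1p_2}$ is non-zero modulo $d$, each $p_2$ confines $p_1$ to at most $2\theta d$ reduced classes. The bound follows from the Brun--Titchmarsh inequality and $d/\varphi(d)\ll\ell$.

Now let $\sqrt{P_0}<d\le x$. For dyadic $P$, put $\kappa=\lceil\log d/\log P\rceil\le2L^{1/4}$, and let $J(d,P)$ count the solutions of
$$
\overline{p_1}+\cdots+\overline{p_\kappa}\equiv\overline{p_{\kappa+1}}+\cdots+\overline{p_{2\kappa}}\pmod d
$$
in primes of $(P,2P]$ not dividing $d$. Let $\cE$ be the set of $d$ in this range for which
\begin{equation}\label{eq-energy}
J(d,P)\le P^{2\kappa}d^{-2/3}
\end{equation}
fails for some dyadic $P$.

If $\kappa=1$, then $J(d,P)\le2P^2/d$ and \eqref{eq-energy} holds. Fix $P$ and $\kappa\ge2$, so that $P^{\kappa-1}<d\le P^\kappa$. The congruence says that $d$ divides the integer
$$
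p_1\cdots p_{2\kappa}\Big(\sum_{i\le\kappa}\frac1{p_i}-\sum_{i>\kappa}\frac1{p_i}\Big),
$$
whose absolute value is at most $P^{3\kappa}$. As $\kappa<P$, this integer vanishes only if the last $\kappa$ primes are a permutation of the first $\kappa$. That accounts for at most $\kappa!P^\kappa\le\frac12P^{2\kappa}d^{-2/3}$ solutions. Otherwise it has $O(P^{\kappa/20})$ divisors. The moduli $d$ violating \eqref{eq-energy} for this $P$ and $\kappa$ therefore satisfy
$$
\sum d^{-2/3}\ll P^{\kappa/20},\qquad\text{whence}\qquad\sum\frac1d\ll P^{\kappa/20-(\kappa-1)/3}\le P^{-\kappa/10}.
$$
Summing over $\kappa\ge2$ and $P$ gives the stated bound for $\cE$.

Let $d\notin\cE$, and let $\kappa_i$ correspond to $P_i$. For $1\le h\le L$, consider
$$
S_h=\sum_{p_1,p_2}e\Big(\frac{ha\,\overline{p_1p_2}}d\Big).
$$
Let $N(\lambda)$ count the $\kappa_2$-tuples of values of $p_2$ whose inverses sum to $\lambda$ modulo $d$. By H\"older's inequality, there are numbers $c(p_1)$ of modulus $1$ such that
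$$
|S_h|^{\kappa_2}\le P_1^{\kappa_2-1}\sum_{\lambda\mods d}N(\lambda)|U(\lambda)|,\qquad U(\lambda)=\sum_{p_1}c(p_1)e\Big(\frac{ha\lambda\overline{p_1}}d\Big).
$$
We have $\sum N(\lambda)\le P_2^{\kappa_2}$ and $\sum N(\lambda)^2=J(d,P_2)$. Since $(ha,d)\le h$, orthogonality gives $\sum|U(\lambda)|^{2\kappa_1}\le hdJ(d,P_1)$. A second application of H\"older's inequality, followed by Cauchy--Schwarz and \eqref{eq-energy}, yields
$$
\Big(\frac{|S_h|}{P_1P_2}\Big)^{\kappa_1\kappa_2}\le\frac{1}{P_1^{\kappa_1}P_2^{\kappa_2}}\sum_\lambda N(\lambda)|U(\lambda)|^{\kappa_1}\le(hd^{-1/3})^{1/2}\le d^{-1/8}.
$$
Now $\log d\ge\frac12L^{3/4}$ and $\kappa_1\kappa_2\le4L^{1/2}$, so $|S_h|\le P_1P_2\exp(-L^{1/4}/64)$. The lemma follows from the Erd\H os--Tur\'an inequality with frequencies up to $L$.
\end{proof}

\subsection{Selberg's polynomials}

For an interval $I\subset\Rr/\Zz$ and $H\ge1$, there are trigonometric polynomials $S^-\le\mathbf 1_I\le S^+$ of degree at most $H$ with $\int|S^\pm-\mathbf 1_I|\le1/H$ (see~\cite[Ch.~1]{montgomery}). Given a box $C=I_1\times\cdots\times I_m$ and degrees $H_1,\ldots,H_m$, put
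$$
G^+=\prod_iS_i^+,\qquad G^-=G^+-\sum_i(S_i^+-S_i^-)\prod_{j\ne i}S_j^+.
$$
Since $S_i^+\ge0$, telescoping the product shows that
\begin{equation}\label{eq-selberg}
G^-\le\mathbf 1_C\le G^+,\qquad\int(G^+-G^-)\le\sum_i\frac2{H_i}\prod_{j\ne i}\Big(|I_j|+\frac1{H_j}\Big).
\end{equation}

\section{The main technical result}\label{sec-main}

Let $s$ be admissible. We call a tuple of classes modulo $s$ \emph{separated} if any two of its entries are incongruent modulo at least $\delta k$ of the $k$ primes dividing $s$. For any class $u$ modulo $s$, define a measure on $(\Rr/\Zz)^m$ by
$$
\int G\,d\mu_u=\frac1{M^m}\sum_{\substack{(a_1,\ldots,a_m)\in A_s^m\\ \text{separated}}}G\Big(\frac{ua_1}s,\frac{u(a_2-a_1)}s,\ldots,\frac{u(a_m-a_1)}s\Big).
$$
We show that $\mu_u$ is usually close to uniform everywhere, at a resolution which in the last $m-1$ variables is finer than the mean spacing $1/M$.

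\begin{proposition}\label{pr-main}
Let $m\ge1$ and $0<\eps<1$. There is $\gamma>0$ such that, for every admissible $s$, all but $O(sL^{-3})$ classes $u$ modulo $s$ satisfy
$$
\int G\,d\mu_u=\int G(t)\,dt+O\Big(M^{-\gamma}\int|G(t)|\,dt\Big)
$$
for every trigonometric polynomial $G$ of degree at most $M^{1-\eps}$ in the first variable and at most $M^{1+\gamma}$ in each of the others.
\end{proposition}

The proof is by high moments, and rests on a count of linear relations. In the next lemma $n=2\nu m$, and a vector of length $n$ is viewed as $2\nu$ \emph{blocks} of length $m$. We call $b\in\Zz^n$ \emph{short} if its entries are at most $X=mM^{1+1/n}$ in absolute value.

\begin{lemma}\label{lm-count}
For every $K\ge1$ there is an integer $\nu\ge1$, independent of $x$ and $s$, with the following property. Let $Z$ be the number of pairs $(a,b)\in A_s^n\times\Zz^n$ such that
\begin{enumerate}
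\item every block of $a$ is separated;
\item $b$ is short, and every block of $b$ is a non-zero vector whose sum is at most $M^{1-\eps}$ in absolute value;
\item $a\cdot b\equiv0\mods s$.
\end{enumerate}
Then $Z\ll M^{n+2-K}$.
\end{lemma}

\begin{proof}
For $a\in A_s^n$, let $V(a)\subset\Qq^n$ be the span of the short vectors $b$ with $a\cdot b\equiv0\mods s$. We first show that few spaces arise in this way, and then bound the contribution of each.

By \eqref{eq-M}, any minor of a matrix of short vectors has absolute value at most $n!X^n<y$. So a non-zero minor is coprime to $s$. For $p\mid s$, let $V_p(a)$ be the span of the short $b$ with $a\cdot b\equiv0\mods p$. By Cramer's rule and the remark on minors, \emph{every} integer vector of $V_p(a)$ satisfies this congruence. Hence $V(a)$ is the span of the short vectors in $\bigcap_{p\mid s}V_p(a)$. This intersection is already attained by $n$ of its terms, allowing repetitions, and $V_p(a)$ depends only on $p$ and $a\mods p$. The number of possible spaces $V(a)$ is thus at most $(kD^n)^n\ll M$.

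It remains to prove that the pairs with $V(a)$ equal to a given space $V$ number $O(M^{n+1-K})$. By (2), we may assume that $V$ has non-zero projection to every block. Let $d=\dim V$, and let $d_0$ be the dimension of $\sigma(V)$, where $\sigma\colon\Qq^n\to\Qq^{2\nu}$ records the block sums. A vector in $V$ is determined by a suitable choice of $d_0$ block sums and $d-d_0$ coordinates. So the number of $b\in V$ satisfying (2) is
$$
\ll M^{(1-\eps)d_0}X^{d-d_0}\ll M^{d+1-\eps d_0}.
$$

To count $a$, choose $d$ coordinates onto which $V$ projects isomorphically. Call them \emph{pivots}, and call the other coordinates \emph{free}. In terms of the standard basis $(\mathbf e_i)$, the space $V$ has a basis indexed by the pivots $i$, namely
$$
v_i=\mathbf e_i-\sum_{j\text{ free}}c_{ij}\mathbf e_j.
$$
Each non-zero $c_{ij}$ is a quotient of non-zero minors, and so is a unit modulo $s$. If $V(a)=V$, then
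\begin{equation}\label{eq-pivot}
a_i\equiv\sum_{j\text{ free}}c_{ij}a_j\pmod s\qquad\text{for each pivot }i.
\end{equation}
Choose the free $a_j$ independently and uniformly from $A_s$, and define the other entries by \eqref{eq-pivot}. Let $\Pi$ be the probability that the resulting vector lies in $A_s^n$ and satisfies (1). There are at most $M^{n-d}\Pi$ vectors $a$ to consider, so $V$ contributes
$$
\ll M^{n+1-\eps d_0}\,\Pi.
$$
This is acceptable if $d_0\ge K/\eps$. We assume that $d_0<K/\eps$, and show that $\Pi\le D^{-Kk}\le M^{-K}$. Note that, by the Chinese Remainder Theorem, the reductions of the free entries modulo the different primes $p\mid s$ are independent.

Fix an integer $S$ with $2D\sqrt{D/S}\le D^{-K}$. Suppose that for some pivot $i$ at least $S$ of the $c_{ij}$ are non-zero. By Lemma~\ref{lm-lo}(1), for each $p\mid s$ the class $a_i\mods p$ lies in $A_p$ with probability at most $D^{-K}$. Then $\Pi\le D^{-Kk}$, as required.

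We may therefore suppose that the set $T_i$ of blocks on which $v_i$ is non-zero has at most $S$ elements, for every pivot $i$. These sets cover all $2\nu$ blocks, so at least $2\nu/S$ of them are distinct. The sunflower lemma of Erd\H os and Rado~\cite{er} says that a sufficiently large family of sets of size at most $S$ contains any prescribed number of sets whose pairwise intersections are all equal. Put $R=\lceil KD^2\delta^{-1}\log D\rceil$. If $\nu$ is large enough, we obtain at least $R+KS/\eps+mS$ pivots $i$ and a set $T_*$ of blocks, contained in each of the corresponding $T_i$, such that the \emph{petals} $T_i\setminus T_*$ are disjoint.

The space $\sigma(V)$ is spanned by $d_0$ of the vectors $\sigma(v_i)$. Hence there are at most $KS/\eps$ blocks on which some vector of $V$ has non-zero sum. Discard those $i$ whose petal contains such a block. Discard also the at most $mS$ pivots that lie in a block of $T_*$. At least $R$ pivots $i$ remain. Each lies in a block of its own petal, and $v_i$ has sum zero on that block.

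Now condition on the free entries in the blocks of $T_*$. For each remaining pivot, \eqref{eq-pivot} becomes
$$
a_i\equiv t_i+\sum_{j\in F_i}c_{ij}a_j\pmod s,
$$
where $t_i$ is fixed, the $c_{ij}$ are units, and the sets $F_i$ of free coordinates are disjoint. Since $v_i$ has sum zero on the block of $i$, the set $F_i$ meets that block.

If $|F_i|\ge2$, Lemma~\ref{lm-lo}(2) shows that $a_i\in A_s$ with probability at most $(1-D^{-2})^k$. If $F_i=\{j\}$, then $j$ is in the block of $i$ and $c_{ij}=1$, so $a_i-a_j\equiv t_i$. In this case (1) is impossible unless $t_i$ is non-zero modulo at least $\delta k$ primes $p\mid s$. When it is, Lemma~\ref{lm-lo}(2) shows that $a_i\in A_s$ with probability at most $(1-D^{-2})^{\delta k}$. The events $a_i\in A_s$ are independent, because the $F_i$ are disjoint. We conclude that
$$
\Pi\le(1-D^{-2})^{\delta kR}\le D^{-Kk},
$$
which completes the proof.
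\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{pr-main}}]
Take $K=2m+3+6/\beta$ in Lemma~\ref{lm-count}, and put $\gamma=\min(1/n,1/(8\log D))$. Let $W_u(h)=\int e(h\cdot t)\,d\mu_u(t)$, and consider the real trigonometric polynomial
$$
\Phi_u(t)=\sum_{h\ne0}W_u(h)e(-h\cdot t),
$$
where $h\in\Zz^m$ is restricted by $|h_1|\le M^{1-\eps}$ and $|h_i|\le M^{1+\gamma}$ for $i\ge2$. For $G$ as in the statement,
$$
\int G\,d\mu_u=W_u(0)\int G(t)\,dt+\int G(t)\Phi_u(t)\,dt.
$$
Two independent uniform elements of $A_s$ differ modulo each $p\mid s$ with probability at least $1/2$. As $\delta\le1/4$, Hoeffding's inequality gives $W_u(0)=1+O(e^{-k/8})=1+O(M^{-\gamma})$. It is therefore enough to prove that $\sup|\Phi_u|\le M^{-\gamma}$ for all but $O(sL^{-3})$ classes $u$.

Write
$$
h_1a_1+\sum_{i\ge2}h_i(a_i-a_1)=\sum_{i\ge1}b_ia_i.
$$
The map $h\mapsto b$ is linear and injective, with $\sum b_i=h_1$ and $|b_i|\le X$. Expanding the power and summing over $u$ by orthogonality, we obtain for every $t$
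$$
\frac1s\sum_{u\mods s}\Phi_u(t)^{2\nu}\le M^{-n}Z\ll M^{2-K}.
$$
The polynomial $\Phi_u^\nu$ has $O(M^{2m})$ frequencies, so the Cauchy--Schwarz inequality and Parseval's identity give $\sup|\Phi_u|^{2\nu}\ll M^{2m}\int\Phi_u^{2\nu}$. By Markov's inequality and \eqref{eq-M}, the proportion of $u$ with $\sup|\Phi_u|>M^{-\gamma}$ is
$$
\ll M^{2\nu\gamma+2m+2-K}\le M^{-6/\beta}\le L^{-3},
$$
as required.
\end{proof}

\section{Close pairs}\label{sec-close}

Proposition~\ref{pr-main} ignores the tuples that are not separated. We now show that for most $q$ these never occur among nearby elements. Put $\theta=L^{-\beta/2}$.

\begin{proposition}\label{pr-close}
Let $0<\eta\le\beta/20$. All but $O(|\cQ(x)|L^{-\beta/4})$ of the $\eta$-typical $q\in\cQ(x)$ have the following property: if $a,a'\in A_q$ are distinct and $\|(a-a')/q\|\le\theta$, then the pair $(a,a')$ is separated modulo $s(q)$.
\end{proposition}

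\begin{proof}
Only $O(xP_0^{-1/5})$ integers $q\le x$ have a divisor in the set $\cE$ of Lemma~\ref{lm-kl}, and we discard them. Suppose that $q$ is one of the remaining $\eta$-typical moduli, and that the property fails for $a,a'$. Then $\Delta=a-a'$ is divisible by all but at most $3\delta\ell$ of the primes of $s(q)$. By \eqref{eq-delta} we have $3\delta\ell\le\beta\ell/2$, so two of the primes dividing both $\Delta$ and $s(q)$, say $p_1$ and $p_2$, exceed $P_0$. Write $q=p_1p_2q'$. Then $q'\in\cQ$, the class $\Delta$ is non-zero modulo $q'$, and
\begin{equation}\label{eq-small}
\Big\|\frac{\Delta\,\overline{p_1p_2}}{q'}\Big\|=\Big\|\frac\Delta q\Big\|\le\theta.
\end{equation}

Let $\cD(q')$ be the set of non-zero elements of $A_{q'}-A_{q'}$ that vanish modulo all but at most $3\delta\ell$ primes of $s(q')$. It contains $\Delta\mods{q'}$, and it does not depend on $p_1$ or $p_2$. Since $w(q')=w(q)$ and $\omega(s(q'))\le3\ell$, we have by \eqref{eq-delta}
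$$
|\cD(q')|\le L^{2\eta}\sum_{i\le3\delta\ell}\binom{\omega(s(q'))}iD^{2i}\le L^{2\eta}\delta^{-3\delta\ell}(1+\delta D^2)^{3\ell}\le L^{\beta/5}.
$$

We now count the triples $(q',p_1,p_2)$ with $p_i\in(P_i,2P_i]$, where $P_1$ and $P_2$ are dyadic. By Lemma~\ref{lm-typ}(1) there are $O(|\cQ(x)|/(P_1P_2))$ choices of $q'$. Fix $q'$ and $\Delta\in\cD(q')$. In lowest terms, $\Delta/q'$ has a denominator $d\ge2$ outside $\cE$, so Lemma~\ref{lm-kl} bounds the number of pairs $(p_1,p_2)$ satisfying \eqref{eq-small}. The total number of triples is thus
$$
\ll|\cQ(x)|\,L^{\beta/5}\,\theta\ell\sum_{P_1,P_2}\frac1{\log P_1\log P_2}\ll|\cQ(x)|\,L^{-3\beta/10}\ell^3,
$$
and the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec-proof}

\subsection{Proof of Theorem \ref{thm2}}

We may assume that $\eps\le1/2$. Apply Proposition~\ref{pr-main} with $\eps/2$ in place of $\eps$. Its conclusion persists if $\gamma$ is decreased, so we may take $\gamma\le\eps/2$. Put $\eta=\gamma\beta/20$.

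We discard the $q\in\cQ(x)$ that are not $\eta$-typical, and the exceptions to Proposition~\ref{pr-close}. We also discard those $q=sw$ for which $u=\overline w\mods s$ is an exception to Proposition~\ref{pr-main}. For a given admissible $s$, this last condition places $w\le x/s$ in $O(sL^{-3})$ classes modulo $s$. Since $s\le\sqrt x$, the number of such $q$ is
$$
\ll\sum_{s\le\sqrt x}\frac s{L^3}\cdot\frac x{s^2}\ll\frac x{L^2}\ll\frac{|\cQ(x)|}L.
$$
Altogether we have discarded $O(|\cQ(x)|L^{-\eta/5})$ moduli.

Let $q=sw$ be one of the others, and put $N=\rho(q)=M\rho(w)$. By \eqref{eq-M}, we have $\rho(w)\le L^\eta\le M^{\gamma/2}$ and $2T/N\le\theta$. After subdividing $I$, we may assume that $N^\eps\le|I|\le2N^\eps<N$. Write $B=B_2\times\cdots\times B_m$. Then $|I|R_m(q;I,B)$ is the number of tuples of distinct $a_1,\ldots,a_m\in A_q$ such that, modulo $1$,
\begin{equation}\label{eq-box}
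\frac{a_1}q\in\frac IN,\qquad\frac{a_i-a_1}q\in\frac{B_i}N\quad(2\le i\le m).
\end{equation}
These conditions imply that $\|(a_i-a_j)/q\|\le\theta$ for all $i$ and $j$. By Proposition~\ref{pr-close}, a tuple satisfying \eqref{eq-box} therefore has distinct entries if and only if it is separated modulo $s$.

Fix the reductions of $a_1,\ldots,a_m$ modulo $w$, in one of $\rho(w)^m$ ways. By \eqref{eq-crt}, the number of tuples to be counted is then $M^m\mu_{\overline w}(C)$, where $C$ is some translate of the box $N^{-1}(I\times B)$. Choose $G^\pm$ as in \eqref{eq-selberg}, with $H_1=M^{1-\eps/2}$ and $H_i=M^{1+\gamma}$ for $i\ge2$. Since $M\le N\le M^{1+\gamma/2}$ and $\gamma\le\eps/2$, we have
$$
\frac1{H_1}\le M^{-\gamma/2}\frac{|I|}N,\qquad\frac1{H_i}\le\frac{M^{-\gamma/2}}N\quad(i\ge2).
$$
Hence $\int|G^\pm-\mathbf 1_C|\ll M^{-\gamma/2}|I|N^{-m}$. Proposition~\ref{pr-main}, applied to $G^+$ and $G^-$, now gives
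$$
\mu_{\overline w}(C)=\frac{|I|}{N^m}\big(\vol(B)+O(M^{-\gamma/2})\big),
$$
whatever the position of $C$. Summing over the reductions modulo $w$, and using $\rho(w)^mM^m=N^m$, we find that $R_m(q;I,B)=\vol(B)+O(M^{-\gamma/2})$. As $M^{\gamma/2}\ge L^\eta$, this proves Theorem~\ref{thm2} with $c=\eta/5$.

\subsection{Proof of Theorem \ref{thm1}}

The passage from correlations to gaps is standard (see~\cite[Appendix~A]{kr}), but we need it in a uniform form. We claim that there is an integer $m_0\ge2$, depending only on $r$ and $\eps$, with the following property: if
\begin{equation}\label{eq-approx}
|R_m(q;I,B)-\vol(B)|\le\frac1{m_0}\quad\text{for all }m\le m_0\text{ and all boxes }B\subset[-m_0,m_0]^{m-1},
\end{equation}
then $E_r(q;\cJ)\le\eps$ for $\cJ=\{j\,:\,\xi_j\in I\}$.

If not, take a sequence of counterexamples with $m_0\to\infty$. In each of them choose $j\in\cJ$ uniformly at random, and let $Y(U)$ be the number of $i\ne j$ with $\xi_i-\xi_j\in U$. For disjoint bounded intervals $U_1,\ldots,U_h$, the joint factorial moment of $Y(U_1),\ldots,Y(U_h)$ of orders $m_1,\ldots,m_h$ equals
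$$
\frac{|I|}{|\cJ|}\,R_{1+m_1+\cdots+m_h}(q;I,U_1^{m_1}\times\cdots\times U_h^{m_h}).
$$
By \eqref{eq-approx}, this tends to $\prod|U_i|^{m_i}$. The method of moments shows that the $Y(U_i)$ converge in law to independent Poisson variables with means $|U_i|$. Now $\xi_{j+i}-\xi_j\le t$ if and only if $Y((0,t])\ge i$. So the vector $(\xi_{j+i}-\xi_j)_{1\le i\le r}$ converges in law to the first $r$ positive points of a Poisson process of intensity $1$, and the $r$ gaps converge to independent exponential variables. Their joint distribution function is continuous, so the convergence is uniform and $E_r(q;\cJ)\to0$. This contradiction proves the claim.

Apply Theorem~\ref{thm2} for each $m\le m_0$, with $T=m_0$ and with $\eps/2$ in place of $\eps$. Together with Lemma~\ref{lm-typ} and \eqref{eq-M}, it shows that all but $O(|\cQ(x)|L^{-c})$ moduli $q\in\cQ(x)$ have $\rho(q)\ge L^{\beta/2}$ and satisfy \eqref{eq-approx} whenever $|I|\ge\rho(q)^{\eps/2}$.

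For such a $q$, let $\cJ=\{j_1,\ldots,j_2\}$ have at least $\rho(q)^\eps$ elements, and put $I=[\xi_{j_1},\xi_{j_2}]$. By the case $m=1$ of \eqref{eq-approx}, an interval of length $\rho(q)^{\eps/2}$ contains at most $2\rho(q)^{\eps/2}<|\cJ|$ of the points $\xi_j$. Hence $|I|\ge\rho(q)^{\eps/2}$, and the claim gives $E_r(q;\cJ)\le\eps$. This proves Theorem~\ref{thm1}.

\end{document}
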